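\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\pt}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[A gap in the canonical class inequality]{A gap in the canonical class inequality\\ and the slope of Kodaira fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a holomorphic family of curves of genus $g\ge2$, the curvature of the
relative canonical bundle and the curvature of the Weil-Petersson metric
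are both expressed by the resolvent $(\Box+1)^{-1}$, applied to the
pointwise norm of the harmonic Kodaira-Spencer form. We estimate this
resolvent with constants that depend neither on the fiber nor on its genus.

It follows that a non-isotrivial semistable fibration over a curve of genus
$b$ with $s$ singular fibers satisfies
$K_{X/C}^2\le\frac{18}{19}(2g-2)(2b-2+s)$. In particular
$c_1^2\le(3-\frac1{19})c_2$ holds for every Kodaira fibration. This gives
an effective answer to LeBrun's question whether the slopes of these
surfaces are bounded away from $3$.
\end{abstract}

\section{Introduction}

A Kodaira fibration is a holomorphic submersion $f:X\to C$ of a compact
complex surface onto a curve, whose fibers are connected and not all
isomorphic. Its slope $c_1^2(X)/c_2(X)$ is larger than $2$, and by the
Miyaoka-Yau inequality it is at most $3$. Liu \cite{liu} excluded the value
$3$. The classical examples have slope at most $7/3$, and Catanese and
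Rollenske \cite{c-r} reached $8/3$. LeBrun asked whether there is an
$\varepsilon>0$ such that all slopes are at most $3-\varepsilon$ (see
\cite{c-r,cat}).

The question is a special case of a question about semistable fibrations.
If the fibers have genus $g\ge2$, the base has genus $b$, there are $s$
singular fibers, and the fibration is not isotrivial, then Vojta's
canonical class inequality \cite{vo} reads
$$
K_{X/C}^2\le(2g-2)(2b-2+s).
$$
It is strict by the work of Tan \cite{tan} and Liu \cite{liu}, but their
arguments do not improve the coefficient. In this article we improve it by
an explicit factor that is independent of $g$, $b$ and $s$.

\begin{maintheorem}\label{mt:1}
Let $f:X\to C$ be a non-isotrivial semistable fibration of genus $g\ge2$
over a curve of genus $b$, with $s$ singular fibers. Then
$$
K_{X/C}^2\le\frac{18}{19}\,(2g-2)(2b-2+s).
$$
\end{maintheorem}

We do not determine the best coefficient. The Wiman-Edge pencil shows that
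it is at least $5/6$.

Our starting point is the method of Schumacher \cite{sch}. For a family of
canonically polarized manifolds with harmonic Kodaira-Spencer form $A$, he
shows that the horizontal curvature $\varphi$ of the relative canonical
bundle solves the fiberwise equation $(\Box+1)\varphi=|A|^2$, and that the
same operator governs the curvature of the direct images. Lower bounds for
the resolvent then turn into hyperbolicity of the base. For curves the
formulas go back to Wolpert \cite{wo1} and Tromba \cite{tr}, and Liu's proof
rests on them.

In \cite{sch} the resolvent is bounded through the heat kernel. Such a bound
applies to every non-negative function, and it depends on the diameter of
the fiber. We use instead that $|A|^2$ is the squared norm of a holomorphic
section. This forces a definite part of its spectral expansion onto the
non-constant eigenfunctions. We denote mean values over a fiber by
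$\av{\,\cdot\,}$.

\begin{maintheorem}\label{mt:2}
Let $A\ne0$ be a harmonic Beltrami differential on a compact hyperbolic
Riemann surface. Then
$$
\frac{\av{|A|}^2}{\av{|A|^2}}+\frac1{18}\cdot
\frac{\av{|A|^2}^2}{\av{\,|A|^2\,(\Box+1)^{-1}|A|^2\,}}\le1 .
$$
\end{maintheorem}

Both quotients are at most $1$, and both would equal $1$ if $|A|$ were
constant. The first one compares the Weil-Petersson norm with the
Teichm\"uller norm. The second one is, up to normalization, the reciprocal
of the holomorphic sectional curvature. For a family over a disk we look at
a point where the Weil-Petersson metric is largest relative to the
Poincar\'e metric. There both quotients are bounded from below by the ratio
of the two metrics, so that this ratio cannot exceed $18/19$.

Two earlier ideas should be mentioned. Astala, Ivrii, Per\"al\"a and Prause
\cite{aipp}, in their study of the Beurling transform, showed that the
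Cauchy-Schwarz comparison of the Weil-Petersson and Teichm\"uller norms
loses a uniform factor. (For a related problem in the disk see Hedenmalm
\cite{he}.) Together with Royden's theorem \cite{ro}, their result yields
some $\varepsilon>0$ in LeBrun's question, though no value for it; we have
not seen this consequence stated. Secondly, two of the three identities
behind Main Theorem~\ref{mt:2} are the lowest spectral identities of
Kravchuk, Maz\'a\v c and Pal \cite{kmp} and Bonifacio \cite{bo}, who use them
to bound the first eigenvalue. We also borrow their way of combining such
identities into a function of one sign. What is added here is the
application to the resolvent, the link with the $L^1$-norm, and the
resulting Schwarz lemma.

For $s=0$ Main Theorem~\ref{mt:1} answers LeBrun's question.

\smallskip

{\bf Application.} {\it Every Kodaira fibration satisfies
$c_1^2(X)\le\left(3-\frac1{19}\right)c_2(X)$.}

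\smallskip

Further consequences concern the Arakelov inequality, fibrations on ball
quotients, and the packing problem for automorphisms from \cite{c-r}.

\section{Fiber integration and curvature}

\subsection{The elliptic equation}
Let $f:\cX\to S$ be a holomorphic family of compact Riemann surfaces of
genus $g\ge2$ over a Riemann surface $S$ with local coordinate $t$. The
fibers carry the metrics $e^{2\sigma(z,t)}|dz|^2$ of curvature $-1$. Their
area elements $dA$ have total mass $4\pi(g-1)$. We write
$$
\av{\psi}=\frac1{4\pi(g-1)}\int_{\cX_t}\psi\,dA,\qquad
\Delta=4e^{-2\sigma}\pt_z\pt_{\ol z},\qquad \Box=-\tfrac12\Delta,
$$
and we denote the resolvent by $G=(\Box+1)^{-1}$.

The Kodaira-Spencer class of $\pt/\pt t$ has a harmonic representative
$$
A=\ol q\,e^{-2\sigma}\,\pt_z\,d\ol z ,
$$
where $q\,dz^2$ is a holomorphic quadratic differential on the fiber. We set
$$
u=|A|^2=|q|^2e^{-4\sigma},\qquad h(t)=\av u .
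$$
Thus $4\pi(g-1)\,h\,|dt|^2$ is the Weil-Petersson metric. The function $h$
is smooth, and it vanishes identically only for isotrivial families.

The form $\omega_\cX=2\ii\,\pt\ol\pt\sigma$ on the total space represents
$2\pi c_1(\cK_{\cX/S})$ and restricts to $dA$ on the fibers. Define
$\varphi$ by
\begin{equation}\label{eq:phi}
\omega_\cX\wedge\omega_\cX=2\varphi\,dA\wedge\ii\,dt\wedge d\ol t .
\end{equation}

\begin{theorem}[\cite{sch}; cf.\ \cite{wo1,tr}]\label{th:sch}
On every fiber $(\Box+1)\varphi=u$ holds. At all points with $h(t)>0$ we
have
\begin{equation}\label{eq:curv}
\pt_t\pt_{\ol t}\log h\ge\frac{2\av{u\,Gu}}{h}.
\end{equation}
\end{theorem}

The second statement is the case $n=p=1$ of the curvature formula for
$R^pf_*\Lambda^p\cT_{\cX/S}$ in \cite{sch}. That formula gives
$R(A,\ol A,A,\ol A)=-2\int u\,Gu\,dA$. The Kodaira-Spencer class is a
holomorphic section of $R^1f_*\cT_{\cX/S}$, so the Laplacian of the logarithm
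of its squared norm is at least $-R(A,\ol A,A,\ol A)/\|A\|^2$.

\subsection{The degree of the fiber integral}
A {\em semistable fibration} $f:X\to C$ is a morphism from a smooth
projective surface onto a smooth curve, whose fibers are connected, reduced
and nodal, and contain no $(-1)$-curves. Let $S\subset C$ be the set of
regular values.

\begin{proposition}[Wolpert]\label{pr:deg}
For a semistable fibration of genus $g\ge2$,
\begin{equation}\label{eq:deg}
K_{X/C}^2=\frac{2g-2}{\pi}\int_S h\,\ii\,dt\wedge d\ol t .
\end{equation}
\end{proposition}

\begin{proof}
The elliptic equation gives $\av\varphi=h$. By \eqref{eq:phi} the right-hand
side of \eqref{eq:deg} is therefore the integral of $(\omega_\cX/2\pi)^2$
over $f^{-1}(S)$. If $S=C$, this is the Chern-Weil formula. In general the
singular fibers do not contribute: by \cite{wo2} the fiber integral of
$(\omega_\cX/2\pi)^2$ extends to $C$ as a positive current without point
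masses, whose degree is the self-intersection number of the relative
canonical class of the stable model (see also \cite[Theorem~1.3]{ssw}). This
number equals $K_{X/C}^2$, since only $(-2)$-curves are contracted.
\end{proof}

\subsection{The Teichm\"uller norm}
The Teichm\"uller norm of the class of a Beltrami differential $\mu$ is
$$
\|\mu\|_T=\sup_{\psi\ne0}\Big|\int\mu\psi\Big|\Big/\int|\psi| ,
$$
where $\psi$ runs through the holomorphic quadratic differentials. On the
disk $D_R=\{|t|<R\}$ we use the Poincar\'e metric $\rho_R|dt|^2$ of
curvature $-4$, so that
$$
\rho_R=\frac{R^2}{(R^2-|t|^2)^2},\qquad \pt_t\pt_{\ol t}\log\rho_R=2\rho_R .
$$
By Royden's theorem \cite{ro} the Teichm\"uller metric is the Kobayashi
metric of Teichm\"uller space. Hence $\|A\|_T^2\le\rho_R$ holds for every
family over $D_R$.

\begin{lemma}\label{le:roy}
For a family over $D_R$ we have $\av u^2\le\rho_R\,\av{\sqrt u}^2$.
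\end{lemma}

\begin{proof}
We may assume $A\neq0$. For $\psi=q\,dz^2$ we have $\int A\psi=\int u\,dA$
and $\int|\psi|=\int\sqrt u\,dA$. So $\|A\|_T\ge\av u/\av{\sqrt u}$.
\end{proof}

\section{Estimates for the resolvent}\label{se:res}

In this section we fix a compact hyperbolic Riemann surface and a
holomorphic quadratic differential $q\,dz^2\ne0$, with
$u=|q|^2e^{-4\sigma}$ as above. Let $u=\sum_\lambda u^{(\lambda)}$ be the
expansion into eigenfunctions, $-\Delta u^{(\lambda)}=\lambda u^{(\lambda)}$,
and put $c_\lambda=\av{(u^{(\lambda)})^2}\ge0$. Then
\begin{equation}\label{eq:spec}
c_0=\av u^2,\qquad \av{u\,Gu}=\sum_\lambda\frac{2}{\lambda+2}\,c_\lambda .
\end{equation}
As $u$ is smooth, $\sum_\lambda\lambda^kc_\lambda$ converges for all $k$.

\begin{proposition}\label{pr:mom}
The following identities hold:
\begin{align}
\sum_\lambda(\lambda-2)\,c_\lambda&=0,\label{eq:m1}\\
\sum_\lambda\lambda(\lambda-3)(\lambda-16)\,c_\lambda&=0,\label{eq:m2}\\
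\big\langle\sqrt u\,\big(\Delta u+\tfrac43u\big)\big\rangle&=0.\label{eq:m3}
\end{align}
\end{proposition}

They are obtained by integration by parts, and we postpone the computation
to Section~\ref{se:comp}.

The resolvent damps the high frequencies. Nevertheless, for our function
$u$ it controls two derivatives.

\begin{lemma}\label{le:res}
$$
\big\langle\big(\Delta u+\tfrac43u\big)^2\big\rangle\le32\,\av{u\,Gu}.
$$
\end{lemma}

\begin{proof}
We have
$$
\frac{64}{\lambda+2}-\Big(\lambda-\frac43\Big)^2+\frac{136}9(\lambda-2)
=\frac{\lambda(16-\lambda)(9\lambda+2)}{9(\lambda+2)},
$$
and
$$
117(9\lambda+2)-73(\lambda-3)(\lambda+2)=(16-\lambda)(73\lambda+42).
$$
Together these give
\begin{multline*}
\frac{64}{\lambda+2}-\Big(\lambda-\frac43\Big)^2+\frac{136}9(\lambda-2)
+\frac{73}{1053}\lambda(\lambda-3)(\lambda-16)\\
=\frac{\lambda(\lambda-16)^2(73\lambda+42)}{1053(\lambda+2)},
\end{multline*}
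which is non-negative for $\lambda\ge0$. Multiply by $c_\lambda$ and sum. By
\eqref{eq:m1} and \eqref{eq:m2} the last two terms on the left drop out. By
\eqref{eq:spec} the first term contributes $32\av{u\,Gu}$, and the second
one contributes $-\av{(\Delta u+\frac43u)^2}$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{mt:2}]
Put $W=\Delta u+\frac43u$ and $\tau=\av{\sqrt u}/\av u$. Then
$$
\av W=\tfrac43\av u,\qquad
\big\langle(1-\tau\sqrt u)^2\big\rangle=1-\frac{\av{\sqrt u}^2}{\av u}.
$$
By \eqref{eq:m3} we have $\av W=\av{(1-\tau\sqrt u)W}$. The Cauchy-Schwarz
inequality and Lemma~\ref{le:res} yield
$$
\frac{16}9\av u^2\le\Big(1-\frac{\av{\sqrt u}^2}{\av u}\Big)\cdot32\,\av{u\,Gu}.
$$
This is the asserted inequality
\begin{equation}\label{eq:key}
\frac{\av{\sqrt u}^2}{\av u}+\frac{\av u^2}{18\av{u\,Gu}}\le1 .
\end{equation}
\end{proof}

The first two identities also bound the resolvent by itself. The usual
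estimate $\av{u\,Gu}\ge\av u^2$ keeps only the term $\lambda=0$ in
\eqref{eq:spec}. It gives the upper bound of Wolpert and Tromba for the
holomorphic sectional curvature of the Weil-Petersson metric.

\begin{proposition}\label{pr:hsc}
We have $\av{u\,Gu}\ge\frac{64}{63}\av u^2$. Hence the Wolpert-Tromba bound
improves by the factor $64/63$ in every genus.
\end{proposition}

\begin{proof}
The function
$$
\frac2{\lambda+2}-\frac{\lambda-2}{126}+\frac{\lambda(\lambda-3)(\lambda-16)}{14742}
=\frac{(\lambda-16)^2(\lambda^2+15\lambda+117)}{14742(\lambda+2)}
$$
is non-negative for $\lambda\ge0$, and its value at $0$ is $64/63$. Multiply
by $c_\lambda$, sum, and use \eqref{eq:spec}, \eqref{eq:m1} and
\eqref{eq:m2}.
\end{proof}

\section{The Weil-Petersson metric on holomorphic disks}

We now combine the two ways in which the Poincar\'e metric controls a
family, namely Lemma~\ref{le:roy} and the curvature estimate
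\eqref{eq:curv}.

\begin{theorem}\label{th:schwarz}
Every holomorphic family of compact Riemann surfaces of genus $g\ge2$ over
a disk $D_R$ satisfies
$$
h\le\frac{18}{19}\,\rho_R .
$$
\end{theorem}

\begin{proof}
Let $0<r<R$, and assume that $h$ does not vanish identically. The function
$h/\rho_r$ tends to zero at the boundary of $D_r$. So it attains its maximum
$M>0$ at some point $t_0\in D_r$. All quantities below are evaluated at
$t_0$, where $\rho_r=h/M$ and $h=\av u>0$.

Since $\log(h/\rho_r)$ has a maximum at $t_0$, inequality \eqref{eq:curv}
gives
$$
\frac{2\av{u\,Gu}}{h}\le\pt_t\pt_{\ol t}\log h\le
\pt_t\pt_{\ol t}\log\rho_r=\frac{2h}{M},
$$
that is,
\begin{equation}\label{eq:M1}
\frac{\av u^2}{\av{u\,Gu}}\ge M .
\end{equation}
Lemma~\ref{le:roy}, applied to $D_r$, gives
\begin{equation}\label{eq:M2}
\frac{\av{\sqrt u}^2}{\av u}\ge\frac h{\rho_r}=M .
\end{equation}
We insert \eqref{eq:M1} and \eqref{eq:M2} into \eqref{eq:key} and obtain
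$M+M/18\le1$. Thus $h\le\frac{18}{19}\rho_r$ on $D_r$. Now let $r\to R$.
\end{proof}

Every tangent vector of Teichm\"uller space is tangent to a Teichm\"uller
disk, on which $\|A\|_T^2=\rho_1$. So the result of \cite{aipp} takes the
following explicit form.

\begin{corollary}\label{co:norms}
On the Teichm\"uller space of genus $g\ge2$ we have
$$
\|\cdot\|_{WP}^2\le\frac{18}{19}\cdot4\pi(g-1)\,\|\cdot\|_T^2 .
$$
\end{corollary}

There is little room left in Theorem~\ref{th:schwarz}. Suppose that $q\,dz^2$
is invariant under a group $\Gamma$ of automorphisms of the fiber, and let
$\lambda_1$ be the first positive eigenvalue of $-\Delta$ on
$\Gamma$-invariant functions. By \eqref{eq:lap} and \eqref{eq:grad} below,
$\av{|\mathrm{grad}\sqrt u|^2}=\av u$. The Poincar\'e inequality then gives
$\av{\sqrt u}^2/\av u\ge1-1/\lambda_1$. The Teichm\"uller disk with Beltrami
coefficients $t\,\ol q/|q|$ has $h(0)\ge\av{\sqrt u}^2/\av u$, as one sees
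by pairing with $q$. So the constant in the theorem cannot be smaller than
$1-1/\lambda_1$. For an orbifold of signature $(0;2,2,2,3)$ the numerical
value $\lambda_1\approx15.79$ is reported in \cite{kmp}. This gives about
$0.936$, whereas $18/19\approx0.947$. We make no use of this numerical value.

\section{The canonical class inequality -- Proof and applications}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Main Theorem~\ref{mt:1}]
Let $S\subset C$ be the set of regular values of $f$. If $S$ were not
hyperbolic, there would be a non-constant holomorphic map $\C\to S$. By
Theorem~\ref{th:schwarz} with $R\to\infty$, the function $h$ of the induced
family over $\C$ would vanish identically, and $f$ would be isotrivial.

So $S$ is covered by the unit disk and carries a complete metric
$\rho\,|dt|^2$ of curvature $-4$. Theorem~\ref{th:schwarz}, applied to the
pull-back of the family to the disk, gives $h\le\frac{18}{19}\rho$ on $S$.
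By the Gauss-Bonnet formula
$$
\frac1\pi\int_S\rho\,\ii\,dt\wedge d\ol t=2b-2+s .
$$
The claim now follows from Proposition~\ref{pr:deg}.
\end{proof}

The Wiman-Edge pencil \cite{dfl} is a pencil of curves of genus $6$ in
$|-2K|$ on the quintic del Pezzo surface. It has $20$ base points and five
singular members, all of which are stable curves. Blowing up the base points
gives a semistable fibration $X\to\PP^1$ with $K_X^2=-15$. Hence
$$
K_{X/\PP^1}^2=K_X^2+8(g-1)=25,\qquad(2g-2)(2b-2+s)=30 .
$$
So the best coefficient in Main Theorem~\ref{mt:1} lies between $5/6$ and
$18/19$.

The slope inequality $K_{X/C}^2\ge(4-4/g)\deg f_*K_{X/C}$ of Xiao \cite{xi}
and Cornalba-Harris \cite{c-h} transfers the gap to the Arakelov inequality,
whose classical coefficient is $g/2$.

\begin{corollary}
Under the assumptions of Main Theorem~\ref{mt:1},
$$
\deg f_*K_{X/C}\le\frac{9g}{19}\,(2b-2+s).
$$
\end{corollary}

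\subsection{The question of LeBrun}
For a semistable fibration with $\delta$ nodes in its fibers we have
\begin{equation}\label{eq:chern}
\begin{aligned}
c_1^2(X)&=K_{X/C}^2+2(2g-2)(2b-2),\\
c_2(X)&=(2g-2)(2b-2)+\delta .
\end{aligned}
\end{equation}
A Kodaira fibration is projective, has $g\ge2$ and $s=\delta=0$, and is not
isotrivial. So Main Theorem~\ref{mt:1} says that
$K_{X/C}^2\le\frac{18}{19}c_2(X)$. Recall that the signature of $X$ equals
$(c_1^2-2c_2)/3$.

\begin{theorem}\label{th:kod}
Every Kodaira fibration $X$ satisfies
$$
c_1^2(X)\le\frac{56}{19}\,c_2(X),\qquad
\mathrm{sign}(X)\le\frac6{19}\,c_2(X).
$$
\end{theorem}

Compact ball quotients have slope $3$, so that none of them is a Kodaira
fibration; this was known from \cite{liu,k-m}. We get a lower bound for the
number of singular fibers that grows with the genus of the base.

\begin{corollary}
Let $f:X\to C$ be a semistable fibration of genus $g\ge2$ over a curve of
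genus $b\ge2$, and assume that $c_1^2(X)=3c_2(X)$. Then $f$ has at least
$(b-1)/9$ singular fibers.
\end{corollary}

\begin{proof}
By \eqref{eq:chern} we have $K_{X/C}^2=(2g-2)(2b-2)+3\delta>0$. So $f$ is
not isotrivial by Proposition~\ref{pr:deg}. Main Theorem~\ref{mt:1} gives
$19(2b-2)\le18(2b-2+s)$.
\end{proof}

\subsection{Packings of automorphisms}
Catanese and Rollenske \cite{c-r} relate the slope problem to the number $m$
of automorphisms of a curve of genus $b$ that can have pairwise disjoint
graphs. They give examples with $m=3(b-1)$, while the bound $3$ for the slope
only yields $m<8(b-1)$. Their construction now gives the following estimate.

\begin{corollary}
If $m$ automorphisms of a curve $B$ of genus $b\ge2$ have pairwise disjoint
graphs, then $m\le\frac{48}7(b-1)$.
\end{corollary}

\begin{proof}
Let $m\geq1$, let $Z\subset B\times B$ be the union of the graphs, and put
$e=2b-2$ and $K_2=\mathrm{pr}_2^*K_B$. Then $Z^2=-me$ and $K_2\cdot Z=me$.

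Let $B'\to B$ be the \'etale covering with group $H_1(B,\Z/2)$, and let $N$
be its degree. It induces the zero map on $H^1(B,\Z/2)$ and on
$H^2(B,\Z/2)$. By the K\"unneth formula, the class of the preimage
$Z'\subset B'\times B'$ of $Z$ is divisible by $2$ in integral cohomology.
By the Lefschetz theorem on $(1,1)$-classes and the divisibility of
$\mathrm{Pic}^0$, the line bundle $\cO(Z')$ has a square root.

Let $X$ be the corresponding double covering of $B'\times B'$, branched
along $Z'$. Since $Z'$ is \'etale over the first factor, $X\to B'$ is a
submersion with connected fibers, say of genus $g$. Its relative canonical
class is the pull-back of $K_2+\frac12Z$. Therefore
$$
K_{X/B'}^2=2N^2\cdot\tfrac34me,\qquad 2g-2=2N\big(e+\tfrac m2\big),\qquad
2g(B')-2=Ne .
$$
The first number is positive, so the fibration is not isotrivial. Main
Theorem~\ref{mt:1} gives $\frac34m\le\frac{18}{19}(e+\frac m2)$, that is,
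$m\le\frac{24}7e$.
\end{proof}

\section{Computation of the moments}\label{se:comp}

It remains to prove Proposition~\ref{pr:mom}. We keep the notation of
Section~\ref{se:res}.

\subsection{Setup}
For $w\in\Z$, a smooth section $\psi\,dz^w$ of $K^{\otimes w}$ is
represented by its coefficient $U=\psi e^{-w\sigma}$ in a unitary frame. We
call $w$ the weight of $U$. Weights add under multiplication, $\ol U$ has
weight $-w$, and $|U|$ is the pointwise norm. The covariant derivatives
$$
\nabla U=2e^{-\sigma}(\pt_z-w\,\sigma_z)U,\qquad
\ol\nabla U=2e^{-\sigma}(\pt_{\ol z}+w\,\sigma_{\ol z})U
$$
raise and lower the weight by one. They obey the Leibniz rule, they are
interchanged by complex conjugation, and the formal adjoint of $\nabla$ is
$-\ol\nabla$. The section is holomorphic if and only if $\ol\nabla U=0$. For
a real function $\psi$ we have $\ol\nabla\nabla\psi=\Delta\psi$ and
$|\nabla\psi|=|\mathrm{grad}\,\psi|$.

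The curvature equation reads $\Delta\sigma=1$. It implies that in weight $w$
\begin{equation}\label{eq:comm}
\ol\nabla\nabla-\nabla\ol\nabla=-2w ,
\end{equation}
and after integration
\begin{equation}\label{eq:bk}
\av{|\nabla U|^2}=\av{|\ol\nabla U|^2}+2w\,\av{|U|^2}.
\end{equation}

\subsection{Derivatives of the quadratic differential}
Put
$$
q_0=qe^{-2\sigma},\qquad q_1=\nabla q_0,\qquad q_2=\nabla q_1 .
$$
These have weights $2$, $3$ and $4$. Let $u_k=|q_k|^2$, so that $u_0=u$.
From \eqref{eq:comm} we get
\begin{equation}\label{eq:low}
\ol\nabla q_0=0,\qquad\ol\nabla q_1=-4q_0,\qquad
\ol\nabla q_2=-4q_1-6q_1=-10q_1 .
\end{equation}

\begin{lemma}\label{le:lap}
We have
\begin{equation}\label{eq:lap}
\Delta u_0=u_1-4u_0,\qquad\Delta u_1=u_2-14u_1+16u_0 ,
\end{equation}
and
\begin{equation}\label{eq:grad}
|\mathrm{grad}\,u_0|^2=u_0u_1 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:low} and its complex conjugate,
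$$
\nabla u_0=q_1\ol{q_0},\qquad\nabla u_1=q_2\ol{q_1}-4q_1\ol{q_0}.
$$
The first equation gives \eqref{eq:grad}. Applying $\ol\nabla$ we find
$$
\Delta u_0=-4u_0+u_1,\qquad\Delta u_1=(-10u_1+u_2)-4(-4u_0+u_1).
$$
\end{proof}

\begin{lemma}\label{le:quart}
We have
\begin{equation}\label{eq:quart}
\av{u_0u_1}=2\av{u_0^2},\qquad\av{u_1u_2}=16\av{u_0u_1}+3\av{u_1^2}.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{eq:bk} to $U=q_0^2$. Here $w=4$, $\nabla U=2q_0q_1$ and
$\ol\nabla U=0$. This gives $4\av{u_0u_1}=8\av{u_0^2}$.

Next apply it to $U=q_1^2$. Here $w=6$, $\nabla U=2q_1q_2$ and
$\ol\nabla U=-8q_0q_1$. This gives
$4\av{u_1u_2}=64\av{u_0u_1}+12\av{u_1^2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:mom}]
By \eqref{eq:lap} the components of $u_1$ and $u_2$ in the eigenspace of
$\lambda$ are
$$
(4-\lambda)\,u^{(\lambda)}\qquad\text{and}\qquad
(\lambda^2-18\lambda+40)\,u^{(\lambda)} .
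$$
So the first equation in \eqref{eq:quart} becomes
$\sum_\lambda(4-\lambda)c_\lambda=2\sum_\lambda c_\lambda$, which is
\eqref{eq:m1}. The second one becomes
$$
\sum_\lambda(4-\lambda)\big[(\lambda^2-18\lambda+40)-16-3(4-\lambda)\big]c_\lambda=0 .
$$
The polynomial in this sum equals
$$
(4-\lambda)(\lambda^2-15\lambda+12)=-\lambda(\lambda-3)(\lambda-16)-24(\lambda-2).
$$
Hence \eqref{eq:m2} follows from \eqref{eq:m1}.

Finally, $\sqrt u=|q_0|$ is a Lipschitz function, and it is smooth outside
a finite set. So we may integrate by parts. With \eqref{eq:grad} and then
\eqref{eq:lap} we obtain
$$
\av{\sqrt u\,\Delta u}
=-\Big\langle\frac{|\mathrm{grad}\,u|^2}{2\sqrt u}\Big\rangle
=-\tfrac12\av{\sqrt u\,u_1}
=-\tfrac12\av{\sqrt u\,(\Delta u+4u)} .
$$
Thus $3\av{\sqrt u\,\Delta u}+4\av{u\sqrt u}=0$, which is \eqref{eq:m3}.
\end{proof}

\begin{thebibliography}{AIPP}

\bibitem[AIPP]{aipp} K.~Astala, O.~Ivrii, A.~Per\"al\"a, I.~Prause,
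Asymptotic variance of the Beurling transform, Geom. Funct. Anal. 25 (2015).

\bibitem[Bo]{bo} J.~Bonifacio, Bootstrapping closed hyperbolic surfaces,
J. High Energy Phys. (2022).

\bibitem[Ca]{cat} F.~Catanese, Kodaira fibrations and beyond: methods for
moduli theory, Japan. J. Math. 12 (2017).

\bibitem[CR]{c-r} F.~Catanese, S.~Rollenske, Double Kodaira fibrations,
J. Reine Angew. Math. 628 (2009).

\bibitem[CH]{c-h} M.~Cornalba, J.~Harris, Divisor classes associated to
families of stable varieties, with applications to the moduli space of
curves, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

\bibitem[DFL]{dfl} I.~Dolgachev, B.~Farb, E.~Looijenga, Geometry of the
Wiman-Edge pencil, I: algebro-geometric aspects, Eur. J. Math. 4 (2018).

\bibitem[He]{he} H.~Hedenmalm, Bloch functions, asymptotic variance, and
geometric zero packing, Amer. J. Math. 142 (2020).

\bibitem[KM]{k-m} V.~Koziarz, N.~Mok, Nonexistence of holomorphic
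submersions between complex unit balls equivariant with respect to a lattice
and generalizations, Amer. J. Math. 132 (2010).

\bibitem[KMP]{kmp} P.~Kravchuk, D.~Maz\'a\v c, S.~Pal, Automorphic spectra
and the conformal bootstrap, Comm. Amer. Math. Soc. 4 (2024).

\bibitem[Li]{liu} K.~Liu, Geometric height inequalities, Math. Res. Lett. 3
(1996).

\bibitem[Ro]{ro} H.~L.~Royden, Automorphisms and isometries of Teichm\"uller
space, in: Advances in the Theory of Riemann Surfaces, Ann. of Math. Studies
66 (1971).

\bibitem[Sch]{sch} G.~Schumacher, Curvature of
$R^{n-p}f_*\Omega^p_{\cX/S}(\cK_{\cX/S}^{\otimes m})$ and applications,
arXiv preprint (2010); see also: Positivity of relative canonical bundles
and applications, Invent. Math. 190 (2012).

\bibitem[SSW]{ssw} J.~Song, J.~Sturm, X.~Wang, Riemannian geometry of
K\"ahler-Einstein currents III: compactness of K\"ahler-Einstein manifolds
of negative scalar curvature, arXiv:2003.04709.

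\bibitem[Ta]{tan} S.-L.~Tan, The minimal number of singular fibers of a
semistable curve over $\PP^1$, J. Algebraic Geom. 4 (1995).

\bibitem[Tr]{tr} A.~J.~Tromba, On a natural algebraic affine connection on
the space of almost complex structures and the curvature of Teichm\"uller
space with respect to its Weil-Petersson metric, Manuscripta Math. 56
(1986).

\bibitem[Vo]{vo} P.~Vojta, Diophantine inequalities and Arakelov theory,
appendix to: S.~Lang, Introduction to Arakelov Theory, Springer, 1988.

\bibitem[Wo1]{wo1} S.~Wolpert, Chern forms and the Riemann tensor for the
moduli space of curves, Invent. Math. 85 (1986).

\bibitem[Wo2]{wo2} S.~Wolpert, The hyperbolic metric and the geometry of the
universal curve, J. Differential Geom. 31 (1990).

\bibitem[Xi]{xi} G.~Xiao, Fibered algebraic surfaces with low slope, Math.
Ann. 276 (1987).

\end{thebibliography}

\end{document}
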